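\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hp}{\mathbb H}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\stm}[1]{\vskip8pt{\sc #1.}}
\newcommand{\prf}{\vskip5pt{\sl Proof.} }
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Quasisymmetric rigidity of infinitely renormalizable maps}
\vskip10pt
\centerline{\sc Large real critical exponents and arbitrary combinatorics}
\vskip10pt

\vskip25pt
\noindent{\bf \S 0 Introduction}
\vskip5pt

Fix a real number $t>1$ and put $Q_t(x)=-|x|^t$. Let ${\cal U}_t$ consist of the maps $f=\phi\circ Q_t$ of $[-1,1]$ into itself for which $\phi$ is an increasing $C^3$-diffeomorphism on $[-1,0]$ with nonpositive Schwarzian derivative and $-1$ is a repelling fixed point of $f$. We call $t$ the {\em critical exponent}, and we write ${\cal A}_t$ for the subclass in which $\phi$ is real analytic.

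A closed symmetric interval $I$ is {\em restrictive} of period $p>1$ if $I,f(I),\dots,f^{p-1}(I)$ have disjoint interiors, $f^p(I)\subset I$ and $f^p(\partial I)\subset\partial I$. The map is {\em infinitely renormalizable} if it has infinitely many restrictive intervals $I_1\supset I_2\supset\cdots$, of periods $p_1<p_2<\cdots$. Its type is {\em bounded} or {\em unbounded} according to the behavior of $p_{n+1}/p_n$. A homeomorphism between intervals is $M$-{\em quasisymmetric} if the images of any two adjacent intervals of equal length have length ratio at most $M$. The following problem is Conjecture~1 of Jiang's paper \cite{j}, stated here for maps with a common exponent.

\stm{Conjecture 1 (Sullivan)} {\em A topological conjugacy between two infinitely renormalizable maps in ${\cal U}_t$ is quasisymmetric.}
\vskip5pt

For bounded type this follows from real bounds, whatever the exponent \cite{j,su}. Jiang singled out the unbounded type as the open case. It has since been settled when $t$ is an even integer, by methods that use the fact that $Q_t$ is then a branched covering of the plane. We treat all sufficiently large real exponents.

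\stm{Theorem 1} {\em There is an absolute constant $t_0$ with the following property. Let $t\ge t_0$ be real, and let $f,\tilde f\in{\cal A}_t$ be infinitely renormalizable, of any type, and topologically conjugate. Then the conjugacy is quasisymmetric on $[-1,1]$.}
\vskip5pt

The classical pullback argument rests on the fact that lifting by a polynomial preserves quasiconformal dilatation. Our first task is to replace this fact. Given an increasing homeomorphism $h$ of $\R$ and a point $c$, the {\em lift} of $h$ at $c$ with exponent $t$ is the odd increasing homeomorphism $h^\sharp$ defined by
\[ |h^\sharp(x)|^t+h(c)=h(|x|^t+c). \]

\stm{Theorem 2} {\em For every $M$ there is an $M'$ such that any number of successive lifts, at arbitrary points and with arbitrary real exponents at least $t_0$, turns an $M$-quasisymmetric homeomorphism into an $M'$-quasisymmetric one.}
\vskip5pt

The idea is to join a homeomorphism to the identity by a path, and to measure the speed of the path by weighted $L^2$ averages of an infinitesimal Beltrami coefficient. The sheets of $z^t$ leave a sector of the half-plane uncovered. We fill it with the angular mean of the vector field, and the variance lost in averaging pays for the transition. So lifting does not increase speed. At a scale where the geometry is bounded it produces a definite gain. We spend this gain to open thin lenses along the real line, inside which the homeomorphism can be reset. No polynomial-like extension is needed.

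For $t=2$ and polynomials, Conjecture~1 was proved by Lyubich \cite{l} and by Graczyk and \'Swi\c atek \cite{gs}. Kozlovski, Shen and van Strien \cite{kss} treated higher degrees, and Clark and van Strien \cite{cs} treated $C^3$ maps with critical points of integer order. For other exponents, Cruz and Smania \cite{crs} and Gorbovickis and Yampolsky \cite{gy} studied renormalization of bounded type for $t$ near an even integer. Monotonicity in the family $|x|^t+c$ is the subject of \cite{lss,br}. For critical circle maps, quasisymmetric rigidity has a real proof \cite{ef}. We know of no earlier proof of Conjecture~1 for all combinatorial types at any exponent other than an even integer.

Theorem~1 falls short of the full conjecture in two ways: it assumes $t\ge t_0$, and it assumes that $\phi$ is analytic. We have not computed $t_0$, which is determined by Lemma~3 alone. The pullback scheme and the use of Poincar\'e neighborhoods come from Sullivan \cite{su}. Asymptotically holomorphic extensions are used in the spirit of \cite{gss,cs}. Deriving a gain from incompatible line fields follows McMullen \cite{mc}.

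\vskip25pt
\noindent{\bf \S 1 The proof of Theorem 1}
\vskip5pt

Lemmas 1 to 6 involve no dynamics, and Theorem~2 is proved after Lemma~3. Lemma~7 collects the real bounds. Lemmas 8 and 9 carry out the pullback.

We write $P(x)=|x|^t$ and $z=x+iy$. The upper half-plane $\Hp$ carries the hyperbolic metric $|dz|/y$, with distance $d$. Maps that are real on an interval are extended across it by reflection.

\stm{Definition 1} {\em A weight is a finite measure $\omega=Wy^{-2}dx\,dy$ on $\Hp$ with $W$ positive and locally Lipschitz. Its mass is $|\omega|$, and its slope is the hyperbolic length of the gradient of $\log W$. It is tame if its slope is at most $5$. It is nearly tame if its slope at $z$ is at most $5+e^{-2d(z,i\R_+)}$.}
\vskip5pt

Finite sums of tame weights are tame. A nearly tame weight satisfies $W\le C|\omega|$.

\stm{Lemma 1} {\em Let $\psi$ be a conformal or anticonformal embedding of $\Hp$ into itself. If $\omega$ is tame, so is $\psi^*\omega$. If $\omega$ is nearly tame and $\psi$ omits $i\R_+$, then $\psi^*\omega$ is again tame.}

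\prf Let $a\le1$ be the hyperbolic norm of $D\psi$. Pick's inequalities for a univalent self-map $az+a_2z^2+\cdots$ of the unit disk say that $|a_2|\le2a(1-a)$, and that $a\le4r/(1+r)^2$ if a point of modulus $r$ is omitted \cite{po}. By the first, the hyperbolic gradient of $\log a^2$ has length at most $4(1-a)$. By the second, $1-a(z)\ge e^{-2d(\psi(z),z_0)}$ for every omitted point $z_0$.

The density of $\psi^*\omega$ is $a^2\,W\circ\psi$. If $\omega$ has slope at most $5+\beta$ at $\psi(z)$, then $\psi^*\omega$ has slope at most $a(5+\beta)+4(1-a)\le5+\beta-(1-a)$ at $z$. This proves Lemma~1.

\stm{Definition 2} {\em A field is a function $v\in H^1_{\rm loc}(\C)$ such that $v(\bar z)=\overline{v(z)}$ and the mean of $|v|$ over $\{|z|<R\}$ is $o(R^2)$ as $R\to\infty$. It is a unit field if}
\[ \int_{\Hp}|\db v|^2\,\omega\le|\omega|\qquad\mbox{\em for every tame weight }\omega. \]

A field with $|\db v|\le1$ is a unit field. The class of unit fields is preserved by real affine changes of coordinate and by adding real affine fields.

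\stm{Lemma 2} {\em The trace of a unit field on $\R$ is continuous and satisfies the Zygmund condition $|v(x+r)+v(x-r)-2v(x)|\le Cr$. If $v(0)=v(1)=0$, then $\int_{|z|<4}(|v|^2+|\nabla v|^2)\le C$. Here $C$ is absolute.}

\prf The weights $|z+i|^{-4}dx\,dy$ and $|(z-x_1)(z-x_2)(z-x_3)|^{-1}dx\,dy$, for distinct real $x_j$, are tame. If $v$ is normalized at $0$ and $1$, then
\[ v(z)=-\frac1\pi\int_{\C}\frac{z(z-1)\,\db v(\zeta)}{\zeta(\zeta-1)(\zeta-z)}\,dA(\zeta). \]
For real $z$, the Cauchy--Schwarz inequality with the second weight bounds this by the $L^1$ norm of the kernel. With affine invariance, this gives the first assertion. The same weight controls the normalizing terms and the part of the integral over $|\zeta|>8$. The first weight bounds the $L^2$ norm of $\db v$ on $|\zeta|<8$, and the Beurling transform is bounded on $L^2$. This proves Lemma~2.

\vskip5pt
A {\em path} of length $\Lambda$ is a family $h_s$, $0\le s\le\Lambda$, of homeomorphisms of $\R$ with $h_0={\rm id}$, which is the flow of a velocity $v_s$ that is measurable in $s$, locally bounded and uniformly Zygmund. Its {\em end map} is $h_\Lambda$. It is a {\em unit path} if almost every $v_s$ is given together with an extension to a unit field. We omit the words ``almost every $s$'' from now on.

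We use the standard description of such flows \cite{ab,re}. By extending $v_s$ with the Beurling--Ahlfors formula, one extends a path to a flow of quasiconformal maps $H_s$. Their Beltrami coefficients $\nu_s$ are Lipschitz in $s$, and the velocity $v_s^0$ of $H_s$ satisfies
\begin{equation}\label{flow}
(\db v_s^0)\circ H_s=\frac{\dot\nu_s}{1-|\nu_s|^2}\,\frac{\partial H_s}{\overline{\partial H_s}}.
\end{equation}
Conversely, a Lipschitz family of symmetric Beltrami coefficients with $\nu_0=0$ gives a path, and (\ref{flow}) holds. For a unit path, Lemma~2 shows that $H_s\circ H_{s'}^{-1}$ is $e^{C|s-s'|}$-quasiconformal.

The next lemma is the main estimate. For a field $v$ on the $w$-plane we put
\[ m(w)=(\bar w/w)\,\db v(w). \]

\stm{Lemma 3} {\em There is an absolute constant $t_0$ such that the following holds for $t\ge t_0$. Let $v$ be a unit field with $v(0)=0$. Then $v(P(x))/P'(x)$ extends to an odd field $v^\sharp$ with these properties.

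{\rm(a)} In the two sectors of half-angle $\pi/t$ about the real axis, $v^\sharp$ is the pullback of $v$ by $(\pm z)^t$.

{\rm(b)} For each nearly tame $\omega$ there are a tame weight $\omega_1$ and a weight $\omega_2$ of slope at most $3$ such that $|\omega_1|+|\omega_2|=|\omega|$, $W_2(ir^t)\ge W(ir)/(Ct)$ for all $r>0$, and
\begin{equation}\label{fold}
\int|\db v^\sharp|^2\omega\le\int|m|^2(\omega_1+\omega_2)-\frac12\int|\Im m|^2\omega_2 .
\end{equation}
In particular the left side is at most $|\omega|$, and $v^\sharp$ is a unit field.

{\rm(c)} If $\db v=0$ for $|w|>R$, then $|\db v^\sharp|\le1/2$ for $|z|^t>CR$.}

\prf All constants here are absolute. Use the coordinate $\zeta=\sigma+i\tau$, with $\zeta=\log w$ on the $w$-plane and $\zeta=t\log z$ on the $z$-plane. The field $v$ becomes $u(\zeta)=e^{-\zeta}v(e^\zeta)$. This function is real on the lines $\tau\in\pi\mathbb Z$, and $\db u=m(e^\zeta)$. By Lemma~2, its $H^1$ norm on unit squares is $O(1+|\sigma|)$. Put
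\[ A(\sigma)=\frac1\pi\int_0^\pi\Re u\,d\tau,\qquad U=u-A,\qquad V(\sigma)=\frac1\pi\int_0^\pi|\db U|^2d\tau. \]
Since $\Im u$ vanishes at $\tau=0$ and $\tau=\pi$, the mean of $\Re\db u$ over $0<\tau<\pi$ is $A'/2$. Hence
\begin{equation}\label{var}
\frac1\pi\int_0^\pi|\db u|^2d\tau=\frac{A'^2}4+V,\qquad \frac1\pi\int_0^\pi|\Im\db u|^2d\tau\le V.
\end{equation}

We first show that $V$ controls $U$. Write $U=a+ib$ on $0<\tau<\pi$. Then
\[ |\nabla U|^2=4|\db U|^2+2(a_\sigma b_\tau-a_\tau b_\sigma). \]
On each vertical segment, $a$ has mean zero and $b$ vanishes at both ends, so $\int|U|^2d\tau\le\int|U_\tau|^2d\tau$. Let $\lambda(\sigma)=e^{-|\sigma-\sigma_0|/2}$. Integration by parts gives
\[ 2\iint(a_\sigma b_\tau-a_\tau b_\sigma)\lambda=2\iint a_\tau b\,\lambda'\le\frac12\iint|\nabla U|^2\lambda . \]
Therefore
\begin{equation}\label{korn}
\iint(|U|^2+|\nabla U|^2)\,\lambda\le C\int V\lambda\,d\sigma .
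\end{equation}

We now define the new field $u^\sharp=t\,v^\sharp/z$ on $0\le\tau\le t\pi$. Assume $t\ge20$ and let $n=\lfloor t/4\rfloor$. For $\tau\le n\pi$, set $u^\sharp=u$. Let $B(\sigma)=U(\sigma+in\pi)$. It is real, and it is the trace of $U$ on $\tau=0$ or on $\tau=\pi$.

Fix an even mollifier $\varphi$ supported in $[-1,1]$, with dilates $\varphi_\varrho$. Fix also a smooth $\chi$ that equals $1$ near $0$ and vanishes on $[1,\infty)$. For $\varrho=\tau-n\pi>0$ and $\tau\le t\pi/2$, set
\[ \Psi=\varrho\,\chi(\varrho)\,(\varphi_\varrho*B)(\sigma),\qquad u^\sharp=A+\Psi_\tau+i\Psi_\sigma . \]
The function $\Psi$ is the usual $H^2$ extension of the data $\Psi=0$, $\Psi_\tau=B\in H^{1/2}_{\rm loc}$. So the traces of $u^\sharp$ on the two sides of $\tau=n\pi$ agree. The trace theorem and (\ref{korn}) give
\begin{equation}\label{layer}
\iint_{|\sigma-\sigma_0|<1}|\Delta\Psi|^2\le C\int V(\sigma)e^{-|\sigma-\sigma_0|/2}d\sigma .
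\end{equation}
On $\tau=t\pi/2$ the function $u^\sharp=A$ is real, and we extend it by reflection in this line. The result is an odd field satisfying (a).

Let $S$ be the middle region $n\pi<\tau<(t-n)\pi$. In its lower half, $2\db u^\sharp=A'+i\Delta\Psi$. The correction is purely imaginary, so there is no cross term:
\begin{equation}\label{pyth}
|\db u^\sharp|^2=\tfrac14A'^2+\tfrac14|\Delta\Psi|^2 .
\end{equation}

Let $\omega$ be nearly tame. The complement of $S$ consists of $2n$ strips of width $\pi$. Each is the image of the upper $w$-half-plane under a conformal or anticonformal map $\psi_j$ that omits $i\R_+$, and $|\db v^\sharp|\circ\psi_j=|m|$. By Lemma~1, $\omega_1=\sum\psi_j^*\omega$ is tame.

On $S$, write $\omega=q\,d\sigma\,d\tau$, and let $\bar q(\sigma)$ be the integral of $q$ across $S$. In the $z$-plane, $S$ lies in $\pi/5\le\arg z\le4\pi/5$, and $q=W/(t\sin\arg z)^2$. Hence the $\zeta$-gradient of $\log q$ is at most $C/t$, and
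\begin{equation}\label{harn}
q\le C\bar q/t,\qquad|\bar q'|\le C\bar q/t,\qquad\bar q(t\log r)\ge W(ir)/(Ct).
\end{equation}
Define $\omega_2=\pi^{-1}\bar q(\sigma)\,d\sigma\,d\tau$ on $0<\tau<\pi$. Its density is $W_2=\pi^{-1}\bar q\sin^2\tau$, so its slope is at most $2+C/t$. Its mass is $\omega(S)$. For large $t$, (\ref{layer}), (\ref{pyth}) and (\ref{harn}) give
\[ \int_S|\db v^\sharp|^2\omega\le\int\frac{A'^2}4\,\bar q\,d\sigma+\frac Ct\int V\bar q\,d\sigma . \]
Choose $t_0$ so that $C/t\le1/2$ for all the constants above. Then (\ref{var}) yields (\ref{fold}).

Finally, in case (c), $A'$ and $V$ vanish for $\sigma>\log R$. The integrals of $V$ over unit intervals are bounded, because $v$ is a unit field. By (\ref{korn}), the holomorphic function $U$ and its derivatives decay exponentially in $\sigma-\log R$. So does $\Delta\Psi$. This proves Lemma~3.

\vskip5pt
{\sl Proof of Theorem 2.} An $M$-quasisymmetric map is the end map of a path with $|\db v_s|\le1$ whose length depends only on $M$. Lift every $h_s$ at $c$. After the translation of $h_s(c)$ to $0$, the velocity of the lifted path is $v_s^\sharp$. By Lemma~3, all successive lifts are unit paths of the same length. Their end maps are therefore uniformly quasisymmetric.

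\vskip5pt
Let $\angle(z,L)$ be the angle under which an interval $L$ is seen from $z$. Let $D_\alpha(L)$ be the union of the interior of $L$ and the set where $\angle(z,L)>\alpha$. Thus $D_{\pi/2}(L)$ is the disk with diameter $L$. Put $\Omega=D_{3\pi/4}([-1,1])$.

\stm{Lemma 4} {\em In Lemma~3, suppose that a univalent map $\gamma$ on $\Omega$ takes $(-1,1)$ $M$-quasisymmetrically onto $(0,r^t)$. Suppose that the Beltrami differential $\gamma^*\db v$ is either even or bounded by $1/2$. Then there is $\kappa=\kappa(M,t)>0$ such that, for all nearly tame $\omega$,}
\[ \int|\db v^\sharp|^2\omega\le|\omega|-\kappa W(ir). \]

\prf Rescale so that $r=1$. The maps $\gamma$ then form a compact family. Put $\alpha=\gamma'/\gamma$ and $e=\bar\alpha/\alpha$, so that $\gamma^*\db v=(m\circ\gamma)\,e$.

The ratio $e(z)/e(-z)$ is not everywhere real. Otherwise the holomorphic function $\alpha(z)/\alpha(-z)$ would be constant, hence equal to $1$. Then $\gamma(x)\gamma(-x)$ would be a positive constant, although it tends to $0$ as $x\to1$.

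By compactness, there is a hyperbolic disk $B\subset\Hp$, of definite radius less than $1$, such that $|\Im(e(z)/e(-z))|$ is bounded below on $\gamma^{-1}(B)$. We may take $\gamma^{-1}(B)$ inside a compact subset of $\Omega\setminus\R$ that depends only on $M$. In the even case, $m(\gamma(z))e(z)=m(\gamma(-z))e(-z)$. It follows that
\[ |m(\gamma(z))|\le C|\Im m(\gamma(z))|+C|\Im m(\gamma(-z))|\qquad(\gamma(z)\in B), \]
and so $\int_B|m|^2\omega_2\le C\int|\Im m|^2\omega_2$.

Let $\beta$ be the hyperbolic distance to $\Hp\setminus B$. For $\delta\le1/2$, the weight $\omega_1+(1-\delta\beta)\omega_2$ is tame. Since $v$ is a unit field,
\[ \int|m|^2(\omega_1+\omega_2)\le|\omega|-\delta\int\beta\,\omega_2+\delta\int\beta|m|^2\omega_2 . \]
In the even case, take $\delta$ so small that the last term is absorbed by the negative term of (\ref{fold}). In the other case, the last term is at most $\frac\delta4\int\beta\,\omega_2$. Since $\int\beta\,\omega_2\ge W_2(i)/C$, Lemma~4 follows.

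\vskip5pt
We need two more operations on paths. Call an odd diffeomorphism $e$ of the sphere that commutes with complex conjugation $\epsilon$-{\em small at scale} $r$ if, in the coordinate $z/r$:
\begin{itemize}
\item $e$ is holomorphic outside $\{1/3<|z|<3\}$;
\item $\db e$ vanishes to infinite order on $\R$;
\item $e(z)/z-1$ has $C^{12}$ norm $O(\epsilon)$ on the sphere.
\end{itemize}
Two real odd holomorphic maps close to the identity can be joined across an annulus to form such a map. One uses an even cutoff function whose $\db$-derivative vanishes to infinite order on $\R$.

Fix $s_0>0$. Let $h_s$ be a path of odd maps, with odd fields $v_s$ and length $\Lambda\ge2s_0$. Let $r>0$ and $r_s=h_s(r)$, and let $e,\tilde e$ be $\epsilon$-small at the scales $r$ and $r_\Lambda$. Define $e_s$ in the coordinate $z/r_s$ as follows. It moves linearly from $e^{-1}$ to the identity during $[0,s_0]$, stays there, and moves linearly to $\tilde e^{-1}$ during $[\Lambda-s_0,\Lambda]$.

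The {\em perturbation at $r$ by $e,\tilde e$} is the path $e_s\circ h_s\circ e$. Its end map is $\tilde e^{-1}\circ h_\Lambda\circ e$, and its fields are $v_s'=(e_s)_*v_s+\dot e_s\circ e_s^{-1}$.

\stm{Lemma 5} {\em Suppose that $v_s/2$ is a unit field and $\omega$ has slope at most $6$. Then the slope of $e_s^*\omega$ at $z$ exceeds that of $\omega$ at $e_s(z)$ by at most $C\epsilon e^{-2d(z,ir_s)}$, and
\[ \int|\db v_s'|^2\omega\le\int|\db v_s|^2\,e_s^*\omega+C\epsilon W(ir_s). \]
The constant depends only on $s_0$ and on the constant in $O(\epsilon)$.}

\prf Normalize so that $r_s=1$ for all $s$. Then $v_s(0)=v_s(1)=0$.

Pass to the disk model centered at $i$. At each boundary point, $e_s$ agrees to second order with a hyperbolic isometry. So, near a point at Euclidean distance $\delta$ from the boundary, it is $O(\epsilon\delta^2)$-close to an isometry in the hyperbolic $C^2$ sense. Since $\delta\asymp e^{-d(z,i)}$, the first assertion follows.

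The functions $\db e_s$, $\nabla\db e_s$ and $\db\dot e_s$ are $O(\epsilon y^8)$ and vanish outside $|z|<4$. By the chain rule,
\[ |\db v_s'|\circ e_s\le|\db v_s|+C\epsilon y^8(1+|v_s|+|\nabla v_s|)\,1_{\{|z|<4\}} . \]
On $|z|<4$, the Euclidean density of $e_s^*\omega$ is at most $Cy^{-8}W(i)$. Square, integrate and apply Lemma~2. This proves Lemma~5.

\vskip5pt
The second operation is {\em welding}. Let $h_s$ be a unit path of length $\Lambda$. Let $\psi,\tilde\psi$ map $\Hp$ conformally onto Jordan subdomains of $\Hp$ with piecewise analytic boundaries. Assume that $\psi$ is real exactly on an arc $L$ of $\R\cup\{\infty\}$, and $\tilde\psi$ exactly on $h_\Lambda(L)$. The complementary domains $Y,\tilde Y\subset\Hp$ are called the {\em gaps}.

Let $k:Y\to\tilde Y$ be $e^\Lambda$-quasiconformal and equal to $\tilde\psi\circ h_\Lambda\circ\psi^{-1}$ on $\partial Y\cap\Hp$. Let $g$ equal $\tilde\psi\circ h_\Lambda\circ\psi^{-1}$ on $\psi(L)$ and $k$ on the rest of the real line. Assume $g(\infty)=\infty$.

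\stm{Lemma 6} {\em The map $g$ is the end map of a unit path $g_s$ of length $\Lambda$, with fields $w_s$. There are conformal embeddings $\psi_s$ of $\Hp$ into itself such that $g_s\circ\psi=\psi_s\circ h_s$ on $L$ and $\psi_s^*\db w_s=\db v_s$. On the gap $Y_s$ of $\psi_s$ we have $|\db w_s|\le1/2$. For tame $\omega$,
\begin{equation}\label{gap}
\int|\db w_s|^2\omega\le|\omega|-\tfrac34\,\omega(Y_s).
\end{equation}
If all the data are symmetric about the imaginary axis, then $g_s$ and $w_s$ can be taken odd.}

\prf Extend $h_s$ to $H_s$ as in (\ref{flow}). On $\psi(\Hp)$, take the Beltrami coefficient $\psi_*\nu_s$. On $Y$, let the coefficient move at each point, at constant hyperbolic speed, from $0$ to the coefficient of $k$. Let $K_s$ be the symmetric solutions that fix $\infty$.

The maps $\tilde\psi H_\Lambda\psi^{-1}$ and $k$ fit together into a quasiconformal map. So we can normalize $K_s$ so that $g_s=K_s|\R$ runs from the identity to $g$. The map $\psi_s=K_s\psi H_s^{-1}$ is conformal. By (\ref{flow}), the velocity $w_s^0$ of $K_s$ satisfies $\psi_s^*\db w_s^0=\db v_s^0$, and $|\db w_s^0|\le1/2$ on $Y_s$.

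The field $v_s-v_s^0$ vanishes on $\R$. By Lemma~2, its gradient and its quotient by $y$ have bounded $L^2$ means on hyperbolic unit disks. Let $X$ be its pushforward by $\psi_s$. By Koebe's theorem, $\nabla X$ and $X/{\rm dist}(\cdot,\partial\psi_s(\Hp))$ have bounded $L^2$ means on Whitney squares. Hence $X$, extended by zero and by symmetry, is a field with zero trace on $\R$. Put $w_s=w_s^0+X$. Lemma~1 now gives (\ref{gap}). All these choices respect the symmetry. This proves Lemma~6.

\vskip5pt
We shall use two facts about angles. If $\psi$ maps $\Hp$ conformally into the upper or lower half-plane and is real on $L$, the maximum principle gives
\begin{equation}\label{ang1}
\angle(\psi(z),\psi(L))\ge\angle(z,L).
\end{equation}
If $\psi$ is real and univalent on a symmetric disk containing $z$ and $L$, then
\begin{equation}\label{ang2}
|\angle(\psi(z),\psi(L))-\angle(z,L)|\le|L|\,|\Im z|\,\sup\Big|\partial_\zeta\partial_x\log\frac{\psi(\zeta)-\psi(x)}{\zeta-x}\Big| .
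\end{equation}
This follows from $\angle(z,[a,b])=\Im\log\frac{z-b}{z-a}$ for $z\in\Hp$.

Now let $f\in{\cal A}_t$ be infinitely renormalizable. All its periodic orbits are repelling by Singer's theorem, and it has no wandering intervals \cite{ms}. For $1\le i\le p_n$, let $I_n^i\ni f^i(0)$ be the interval that $f^{p_n-i}$ maps diffeomorphically onto $I_n$. These intervals have disjoint interiors, and their maximal length tends to $0$. The {\em real bounds} \cite{su,ma,ms}, valid for every exponent $t>1$, state that there is $b'>1$ such that, for large $n$, $f^{p_n-1}$ maps a neighborhood of $I_n^1$ diffeomorphically onto $b'I_n$.

Rescale $I_n$ linearly to $[-1,1]$, sending its periodic endpoint to $1$. Then $f^{p_n}$ becomes $F_n=\Gamma_n^{-1}\circ P$, where $\Gamma_n$ is increasing, $\Gamma_n(1)=1$ and $-1<F_n(0)<0$. Let $J_n\subset I_n$ be the interval with endpoints $\pm f^{p_n}(0)$. Let $J_n'$ be its preimage in $I_n$ under $f^{p_n}$.

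\stm{Lemma 7} {\em Let $f,\tilde f\in{\cal A}_t$ be infinitely renormalizable and conjugate. There are $b\in(1,2)$, $\rho\in(0,1/4)$ and $C$ such that the following holds for both maps. Put $T=[-b,b]$.

{\rm(a)} For large $n$, the maps $f^{p_n-i}:I_n^i\to I_n$ have distortion at most $C$, and $C^{-1}\le\Gamma_n'\le C$ on $T$. For each $\epsilon>0$ and $n\ge n(\epsilon)$, the map $\Gamma_n$ is univalent near the closure of $D_\epsilon(T)$.

{\rm(b)} For large $n$, we have $\Gamma_n(b)<b^t$, $F_n(0)\le-1/C$ and $J_n\subset{\rm int}\,J_n'$.

{\rm(c)} Along some infinite sequence of levels $n$, the intervals $I_n^i$ with $0<i<p_n$ miss $(1+4\rho)J_n'$. Along this sequence, either $|J_n'|/|J_n|\to1$ for both maps, or $|J_n'|/|J_n|\ge1+\rho$ for both.}

\prf Take $b<b''<b'$. The distortion bounds follow from the real Koebe principle. That principle also shows that the pullbacks $L_i$ of $b''I_n$ satisfy $|L_i|\le C|I_n^i|$. Hence $\sum|L_i|^2\to0$.

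Pull back $D_{\epsilon/2}(b''I_n)$ along the cycle. Roots do not decrease the angle, by (\ref{ang1}). As long as the angle exceeds $\epsilon/4$, each application of $\phi^{-1}$ decreases it by at most $C|L_i|^2/\epsilon$, by (\ref{ang2}). For large $n$, the pullback can therefore be completed univalently. This gives (a). It also shows that the $F_n$ are precompact, and that their limits have negative Schwarzian derivative.

Between two repelling fixed points of an increasing map lies a nonrepelling one. So $F_n(x)<x$ on $[0,1)$, and $F_n(x)>x$ on $(1,x_n]$, where $x_n=\Gamma_n(b)^{1/t}$. If $F_n(0)$ were close to $0$, there would be an attracting fixed point. This gives (b).

By the minimum principle, every limit $F$ also satisfies $F(x)<x$ on $[0,1)$. Consider the number of iterates of $|F_n(0)|$ that stay positive. It is the same for $f$ and $\tilde f$, and it tends to infinity along a subsequence exactly when $|F_n(0)|\to1$. In that case $|J_n'|/|J_n|\to1$. If it stays bounded, then $|J_n'|/|J_n|$ and $|I_n|/|J_n'|$ stay away from $1$. This gives the dichotomy in (c). It also proves (c) when $p_{n+1}=2p_n$ for all large $n$, since the number is then bounded.

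Otherwise, take the levels with $p_n>2p_{n-1}$. At these levels the closed intervals $I_n^i$ are disjoint. Let $x$ be a rescaled endpoint of some $I_n^i\ne I_n$, and suppose $|x|\le x_n$. Then $F_n(x)>1$ is a fixed point of the rescaled $f^{p_n}$, so $F_n(x)>x_n$. By (a), $|x|$ is bounded away from $1$. This proves Lemma~7.

\vskip8pt
We now set up the pullback for the maps $f,\tilde f$ of Theorem~1. Objects attached to $\tilde f$ carry a tilde. The order of choices is as follows: first a small $s_0$, then a small $\epsilon$ (both in Lemma~8), then an {\em upper level} $n\ge n(\epsilon)$. These stay fixed. Last comes a {\em lower level} $N$, which tends to infinity along the sequence of Lemma~7(c).

{\em The upper level.} Let $\theta$ be multiplication by $1-\epsilon/\pi$ in the coordinate $\log\frac{b+z}{b-z}$. It maps $\Hp$ onto $D_\epsilon(T)\cap\Hp$. Put $b_1=(2+b)/3$ and $b_2=(1+2b)/3$. Let $\eta$ be $\epsilon$-small at scale $b$, equal to $\theta$ on $|z|\le b_1$ and to the identity on $|z|\ge b_2$. Define
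\[ \psi=\Gamma_n\circ\theta,\qquad G=\psi^{-1}\circ P\circ\eta, \]
and define $\tilde\psi,\tilde G$ in the same way. On $X=\theta^{-1}[-1,1]$ we have $G=\theta^{-1}F_n\theta$.

The gaps of $\psi$ and $\tilde\psi$ have piecewise analytic boundaries, with two corners of angle $\epsilon$. Using Lemma~7(b), fix a quasiconformal map $k$ between them that equals $\tilde\psi\circ\psi^{-1}$ on the boundary arc in $\Hp$, and equals the identity on $[b^t,\infty)$ and near $\infty$.

{\em The lower level.} Transfer the restrictive intervals of level $N$ to the coordinate of $G$. Lemma~7 remains valid there, with constants independent of $\epsilon$, $n$ and $N$, after decreasing $\rho$. Write $p=p_N/p_n$, and write $J$ and $J'=[-r,r]$ for the images of $J_N$ and $J_N'$. For $1\le i\le p$, let $J^i$ be the interval with endpoint $G^i(0)$ that $G^{p-i}$ maps diffeomorphically onto $J$. Thus $J^p=J$ and $J'=G^{-1}(J^1)$.

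Let $\ell$ be the increasing linear map with $\ell(J)=\tilde J$. Put
\[ E=\{x\in\R:|x|\ge b\}\cup J^1\cup\dots\cup J^p . \]
Let $h_E$ be the identity for $|x|\ge b$, and $\tilde G^{-(p-i)}\circ\ell\circ G^{p-i}:J^i\to\tilde J^i$ on $J^i$. It is increasing, and it takes $G(0)$ to $\tilde G(0)$. We call a unit path {\em admissible} if its end map equals $h_E$ on $E$.

Put $\tilde J''=\ell(J')$ in the first case of Lemma~7(c), and $\tilde J''=\tilde J'$ in the second. In both cases $\ell|J$ extends to an odd piecewise linear map $\ell':J'\to\tilde J''$ of bounded distortion, and $|\tilde J''|/|\tilde J'|=1+O(\epsilon)$ for large $N$.

Let $\vartheta$ map $\Hp$ conformally onto the complement in $\Hp$ of the closed lens $\overline{D_{\pi-\epsilon}(J')}$, fixing $\pm r$ and $\infty$. Define $\tilde\vartheta$ in the same way for $\tilde J''$. Let $\xi$ be $\epsilon$-small at scale $r$, equal to the identity on $|z|\le(1+\rho)r$ and to $\vartheta$ on $|z|\ge(1+2\rho)r$. Let $\tilde\xi$ join, in the same way, the linear map $\tilde J''\to\tilde J'$ to $\tilde\vartheta$.

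The odd map $h'=\tilde G^{-1}h_EG:J'\to\tilde J'$ has bounded distortion, by Lemma~7(a). We need a symmetric quasiconformal map $k'$ between the two lenses. It should equal $\ell'$ on $J'$ and $\tilde\vartheta\,\tilde\xi^{-1}h'\vartheta^{-1}$ on the upper arc. In the coordinate $\log\frac{r+z}{r-z}$ and its analogue for $\tilde J''$, both lenses are strips of width $\epsilon$. Both boundary maps are bi-Lipschitz there and move points a bounded distance. Linear interpolation gives $k'$, with dilatation bounded independently of $N$.

Fix $\Lambda_*\ge2s_0$, independent of $N$, so that $k$ and $k'$ are $e^{\Lambda_*}$-quasiconformal. Let $h_s$ be an admissible path of length $\Lambda\ge\Lambda_*$. A {\em step} consists of five operations, none of which changes $\Lambda$.
\begin{enumerate}
\item Weld with $\psi,\tilde\psi,k$, normalizing so that $0$ and $b^t$ stay fixed.
\item Lift at $0$, using the fields of Lemma~3.
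\item Perturb at $b$ by $\eta,\eta$.
\item Perturb at $r$ by $\xi,\tilde\xi$.
\item Weld with $\vartheta,\tilde\vartheta,k'$, normalizing so that $\pm b$ stay fixed.
\end{enumerate}
After operation 3, the end map $h'$ is the identity for $|x|\ge b$, and
\begin{equation}\label{conj}
\tilde G\circ h'=h_\Lambda\circ G\qquad\mbox{on }X.
\end{equation}
Operations 4 and 5 change $h'(x)$ only if $x\in(1+3\rho)J'$ or $h'(x)\in(1+3\rho)\tilde J'$, and they replace $h'$ by $\ell$ on $J$. So the new end map again equals $h_E$ on $E$. The new maps and fields are odd.

We start from a path whose end map is a bi-Lipschitz extension of $h_E$. We take its length $\Lambda_0\ge\Lambda_*$ so large that $|\db v_s|\le1/2$ everywhere. This length depends on $N$. We then apply steps indefinitely.

After every $p$ steps we allow a {\em shortening}. This is a modification that leaves $h_s$ unchanged on $E$, leaves $v_s$ unchanged on the disks $D_{\pi/2}(h_s(J^i))$, and preserves oddness. It is followed by speeding up time by a constant factor between $1$ and $2$. The result is required to be a unit path of length at least $\Lambda_*$.

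\stm{Lemma 8} {\em If $s_0$ and then $\epsilon$ are small enough, independently of $n$ and $N$, every step of this process yields an admissible path.}

\prf We use induction on the steps. Operations 1, 2 and 5 preserve unit paths, by Lemmas 6 and 3. It remains to show that the field after operations 3 and 4 is a unit field for $s\le s_0$. The case $s\ge\Lambda-s_0$ is the same, with $\tilde G$ in place of $G$.

Consider any path for which $v_s/2$ is a unit field. We choose $s_0$ so small that, for $s\le2s_0$, its normalized maps are close to the identity and uniformly H\"older of exponent $1/2$ in the spherical metric. By Lemmas 3 and 5, this applies to the path after operation 3 when $\epsilon$ is small.

Let $g_s$ and $w_s$ be the path and the field after operation 1. We verify the hypothesis of Lemma~4 for $w_s$ at two scales, with $M$ independent of $\epsilon$, $n$ and $N$.

At the upper scale, let $\gamma$ be $\psi_s$ composed with the affine map of $[-1,1]$ onto $h_s([G(0),-G(0)])$. Since $\psi_s=g_s\psi h_s^{-1}$ on this interval, $\gamma$ is uniformly quasisymmetric. By Lemma~7(a) and (b), its image is $(0,R)$ with $R\asymp1$. The differential $\gamma^*\db w_s$ is bounded by $1/2$ in the first step and is even in all later steps.

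At the lower scale, we follow the cycle. For $1\le i<p$, an earlier step carries the image of $J^{i+1}$ at time $s$ to the image of $J^i$ under the next path. It does so by a composition of five maps: $\psi_s$, a root $\pm w^{1/t}$, the two perturbations $e_s$, and $\vartheta_s$. Where these are holomorphic, they carry $\db$ of the old field to $\db$ of the new one.

The first, second and fifth maps do not decrease the angle under which the interval is seen, by (\ref{ang1}). The perturbations are the identity except near the two ends of the time interval. At those times they are holomorphic on the disk that has the interval as diameter, with a definite margin. This follows from $J^i\subset X$, Lemma~7(c) and the choice of $s_0$.

By (\ref{ang2}) and the H\"older bound, the first perturbation changes the angle on this disk by at most $C\epsilon|J^i|$. For the second, apply (\ref{ang2}) in the coordinate $r_s/z$. The change is at most $C\epsilon$ times the length of $\{r/x:x\in J^i\}$. Both families of intervals are disjoint and lie in a bounded interval. So the total loss along the cycle is at most $C\epsilon$, which we make less than $\pi/4$.

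It follows that $D_{3\pi/4}$ of the image of any $J^i$ is carried univalently along the cycle to the image of $J^1$. It stays inside the disks of angle $\pi/2$, so a shortening only multiplies the field on it by a constant.

During the first $p$ steps, start this chain from the initial path, where $|\db v_s|\le1/2$. Afterwards, start it from $J^p=J$, $p-1$ steps earlier, where the field is odd. Compose the chain with the current $\psi_s$ and with an affine map, to obtain $\gamma$ on $\Omega$. Then $\gamma^*\db w_s$ is bounded by $1/2$ or is even. Up to the affine map, $\gamma$ is given on the real line by
\[ g_s\circ\psi\circ G^{-(i-1)}\circ(h_{s'}^{\rm old})^{-1},\qquad s'\le2s_0 . \]
This is uniformly quasisymmetric, by Lemma~7(a). Its image $g_s\psi(J^1)$ has the form $[0,R]$ with $R^{1/t}\asymp r_s$.

Average the two conclusions of Lemma~4. We obtain $\kappa>0$, independent of $\epsilon$, $n$ and $N$, such that
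\begin{equation}\label{two}
\int|\db w_s^\sharp|^2\omega\le|\omega|-\kappa\big(W(ib)+W(ir_s)\big)
\end{equation}
for all nearly tame $\omega$.

Now take a tame weight and pull it back by the two perturbations. By Lemma~5, the result is nearly tame for small $\epsilon$. It has the same mass, and a comparable density at $ib$ and $ir_s$. The two errors in Lemma~5 add up to at most $C\epsilon(W(ib)+W(ir_s))$. For small $\epsilon$, (\ref{two}) absorbs them. This proves Lemma~8.

\stm{Lemma 9} {\em For fixed $N$ and $\Lambda_0$ there is $\delta>0$ with the following property. After any block of $p$ steps, if $\Lambda>2\Lambda_*$, there is a shortening that multiplies $\Lambda$ by $\sqrt{1-\delta/2}$.}

\prf The constants here may depend on $N$ and $\Lambda_0$, but not on $s$ or on the block. All paths have length at most $\Lambda_0$. So the maps $H_s$ and $K_s$ of Lemma~6, and hence $\psi_s$ and $\vartheta_s$, lie in compact families. In particular, the gap of the last welding contains a disk of definite size. By (\ref{gap}),
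\begin{equation}\label{spare}
\int|\db v_s|^2\omega\le|\omega|-cW(i)\qquad\mbox{for tame }\omega .
\end{equation}

Next, $|\db v_s|\le1/2$ on a spherical neighborhood of definite size of $h_s(E)\cup\{\infty\}$. Near $h_s(J)$ this holds because $J\subset{\rm int}\,J'$ and the gap of operation 5 covers $h_s(J')$. The chains in the proof of Lemma~8 carry this bound to every $h_s(J^i)$ within the block. Near the real points with $|x|\ge b$, it comes from the gap of operation 1 and Lemma~3(a). Near $\infty$ it follows from Lemma~3(c), because $k$ is conformal there. By oddness, the bound also holds near $-h_s(E)$. On slightly smaller neighborhoods, away from $\infty$, $v_s$ is bounded, by Lemma~2 and the Cauchy formula.

Choose a smooth even function $\chi_s$ on the sphere, with $\chi_s(\bar z)=\overline{\chi_s(z)}$, such that:
\begin{itemize}
\item $\chi_s=1$ on $h_s(E)$, near $\infty$, and on the disks $D_{\pi/2}(h_s(J^i))$;
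\item on $\R$ we have $0\le\chi_s\le1$ and $\db\chi_s=0$;
\item near $\R$, its support lies in the smaller neighborhoods.
\end{itemize}
These functions can be taken measurable in $s$, with uniformly bounded derivatives. Then $|\db(\chi_sv_s)|\le2/3$ outside a fixed compact subset of $\Hp$. By Lemma~2,
\[ \int|\db(\chi_sv_s)|^2\omega\le\tfrac12|\omega|+CW(i)\qquad\mbox{for tame }\omega . \]

Put $v_s^*=(1-\delta)v_s+\delta\chi_sv_s$, where $\delta\le1/2$ and $\delta C\le(1-\delta)c$. Convexity and (\ref{spare}) give
\[ \int|\db v_s^*|^2\omega\le(1-\delta/2)|\omega| . \]
Flows of Zygmund fields are unique, so the flow of $v_s^*$ agrees with $h_s$ on $E$. Speeding up time by the factor $(1-\delta/2)^{-1/2}$ gives the shortening. This proves Lemma~9.

\vskip8pt
{\sl Proof of Theorem 1.} Fix $N$. By Lemmas 8 and 9, finitely many shortenings bring the length into $[\Lambda_*,2\Lambda_*]$. Continue from there with steps only. The end maps $h^j$ fix $0$ and $\pm b$. They and the intermediate maps $h'$ are quasisymmetric with a constant independent of $j$ and $N$. By (\ref{conj}),
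\[ \tilde G\circ h^{j+1}=h^j\circ G \]
on $X$, outside a neighborhood of $0$ that shrinks to $\{0\}$ as $N\to\infty$.

Let $N\to\infty$, shift the indices and pass to a diagonal subsequence. We obtain quasisymmetric maps $h^0,h^{-1},h^{-2},\dots$, all fixing $0$, with
\[ \tilde G^j\circ h^0=h^{-j}\circ G^j\qquad\mbox{on }X. \]
So $h^0$ takes each preimage of $0$ under an iterate of $G$ to the preimage of $0$ for $\tilde G$ with the same itinerary. These points are dense in $X$. Hence $h^0|X$ is the conjugacy between $G$ and $\tilde G$. It follows that the conjugacy $H$ from $f$ to $\tilde f$ is quasisymmetric on $I_n$.

It remains to pass to $[-1,1]$. By Ma\~n\'e's theorem \cite{ms}, $f$ is uniformly expanding along orbits that avoid $\frac12I_n$, and $\tilde f$ is uniformly expanding along orbits that avoid $H(\frac12I_n)$. Given an interval $L$, let $j$ be the first time at which $f^j(L)$ meets $\frac12I_n$ or has length at least $|I_n|/4$. By the expansion, $f^j|L$ and $\tilde f^j|H(L)$ have bounded distortion. In particular, the two halves of $L$ have images of comparable length under $f^j$.

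Either $f^j(L)\subset I_n$, where $H$ is quasisymmetric, or $f^j(L)$ has definite length, and we use the uniform continuity of $H^{-1}$. In both cases, $H$ takes these two images to intervals of comparable length. Pulling back by $\tilde f^j$, we see that $H$ takes the two halves of $L$ to intervals of comparable length. This completes the proof of Theorem~1.

\end{document}
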